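\documentclass[12pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,bm,cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\cS}{{\mathcal S}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\br}{{\mathbf r}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bJ}{{\mathbf J}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Van der Waals interaction at fixed coupling:\\
from London to Casimir-Polder without the dipole approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Casimir-Polder law is known at fourth order in the charge, and to all orders for harmonic atoms in the dipole approximation. We prove it for the exact ground-state energy of two spinless hydrogen atoms, or two harmonic atoms, minimally coupled to the quantized electromagnetic field. The coupling is fixed, and we use neither the dipole approximation nor an infrared cutoff. The ultraviolet cutoff energy must be a sufficiently small fraction of $mc^2$. We show that the interaction energy is a single frequency integral over the electric and magnetic polarizabilities of one dressed atom, up to a relative error $O(1/R)$. This error is uniform across the crossover from $R^{-6}$ to $R^{-7}$. The coefficient of $R^{-7}$ is the one predicted by Feinberg and Sucher.
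\end{abstract}

\section{Introduction}
\label{sec:intro}

Noble gases condense, and neutral colloidal particles aggregate, because atoms attract each other over distances much larger than their size. The form of this attraction has long been accepted. Deducing it from the Hamiltonian of electrons and photons, with control over what is neglected, has proved much harder.

London~\cite{London} traced the force to correlated dipole fluctuations and found an energy proportional to $R^{-6}$, where $R$ is the distance between the nuclei. For purely electrostatic interactions this is now a theorem~\cite{MorganSimon,LiebThirring,AS}. Casimir and Polder~\cite{CP} included the radiation field at fourth order in the charge and found that the decay eventually becomes $R^{-7}$. Feinberg and Sucher~\cite{FS} added the magnetic contributions by means of dispersion relations. Recently, Saba and Fosco~\cite{SF} obtained both regimes from imaginary-time correlation functions. They treat harmonic atoms in the dipole approximation, to all orders for the instantaneous interaction and to fourth order for the retarded one.

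Less is known beyond fourth order. Harmonic atoms in the dipole approximation form a quadratic system, whose perturbation series can be summed~\cite{Renne,FH}, and Miyao~\cite{Miyao} proved an $R^{-7}$ law for a model of that kind. Koppen~\cite{Koppen} dropped the harmonic binding, but kept the dipole approximation and studied individual terms of the series. Miyao and Spohn~\cite{MS1} considered the full Hamiltonian of two hydrogen atoms and expanded in cumulants of the interatomic action. They assumed that the cumulants beyond the second can be ignored, and their magnetic coefficients differ from those of Ref.~\cite{FS}. In Ref.~\cite{MS2} they conjectured scaling limits for the crossover, and singled out the large-$R$ behavior at small but fixed coupling as a difficult problem. It is described as open in Ref.~\cite{Miyao}, and we know of no later solution.

Our goal is to solve this problem for ultraviolet cutoffs up to a fixed small fraction of $mc^2$. The main result, Eq.~(\ref{eq:main}), gives the exact interaction energy up to a relative error $O(1/R)$, with one constant for both regimes. It implies the $R^{-7}$ law at fixed coupling, Eq.~(\ref{eq:CP}). It also bounds the error of the fourth-order formula of Refs.~\cite{CP,SF}, in Eq.~(\ref{eq:fourth}).

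The expansion around two dressed atoms is the idea of Ref.~\cite{MS1}. To control it we use a cluster expansion in imaginary time. Such expansions were developed for Brownian paths in Ref.~\cite{LM}, for double stochastic integrals with a pinning potential in Ref.~\cite{GL}, and for ground-state energies of massless models in Ref.~\cite{AH}. The version given here covers the Coulomb potential and unbounded multipole moments. We combine it with the Power-Zienau-Woolley transformation~\cite{PZ,Woolley}, applied path by path and only to the interatomic part of the action.

The plan is the following. Section~\ref{sec:system} defines the model. In Sec.~\ref{sec:time} we pass to imaginary time, state the bounds on connected correlation functions, and construct the dressed polarizabilities. The interaction energy is obtained in Sec.~\ref{sec:ret}, and Sec.~\ref{sec:conc} contains our conclusions. Two appendices prove the estimates stated in Sec.~\ref{sec:time}.

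\section{The system}
\label{sec:system}

We use Gaussian atomic units, $\hbar=m=e=1$, so that $c$ is the inverse fine-structure constant. The nuclei sit at $\bR_A$ and $\bR_B$, with $\bR=\bR_A-\bR_B$ and $R=|\bR|$. Two spinless electrons are at $\bR_A+\br_A$ and $\bR_B+\br_B$.

Every charge has the profile $\varphi(\bx)=\Lambda^3\varphi_1(\Lambda\bx)$. Here $\varphi_1\geq0$ is smooth, radial, supported in the unit ball and of unit integral. Its Fourier transform is normalized by $\hat\varphi(0)=1$. The smeared Coulomb potential $v=\varphi*\varphi*|\bx|^{-1}$ satisfies $0<v\leq1/|\bx|$. The Hamiltonian is that of nonrelativistic QED~\cite{Spohn,MS2}:
\begin{align}
H_R&=\sum_{a=A,B}\Big[\tfrac12:\!\big(\bp_a+c^{-1}\boldsymbol{\mathcal A}(\bR_a+\br_a)\big)^2\!:+V(\br_a)\Big]+W+H_{\rm EM}\;,\label{eq:H}\\
W&=v(\bR)+v(\bR+\br_A-\br_B)-v(\bR+\br_A)-v(\bR-\br_B)\;.
\end{align}
We treat two binding potentials at once: $V=-v$, which describes hydrogen, and $V=\frac12\Omega^2\br^2$, which is the atom of Ref.~\cite{SF}. Normal ordering only subtracts a constant. The operator $H_{\rm EM}$ assigns the energy $c|\bk|$ to each photon. The smeared Coulomb-gauge potential $\boldsymbol{\mathcal A}$ has the free imaginary-time correlator
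\begin{equation}
c^{-2}\langle{\mathcal A}^i(\bx,t){\mathcal A}^j(\by,s)\rangle=\int d\sigma\,\Pi^{ij}\,e^{i\bk\cdot(\bx-\by)-c|\bk||t-s|}\;,\qquad
d\sigma=\frac{2\pi\hat\varphi^2}{c|\bk|}\frac{d^3k}{(2\pi)^3}\;,
\end{equation}
where $\Pi$ projects onto the plane orthogonal to $\bk$.

Let $E(R)$ be the bottom of the spectrum of $H_R$, with no symmetry imposed on the electrons. Let $E_1$ be the bottom of the spectrum of $H_1$, the Hamiltonian of one atom coupled to the field. We study
\begin{equation}
E_I(R)=E(R)-2E_1
\end{equation}
in the parameter range
\begin{equation}\label{eq:range}
\Lambda\geq1\;,\qquad \varepsilon\equiv(\Lambda/c)^{3/2}\leq\varepsilon_0\;,\qquad R\geq R_0\;.
\end{equation}
The ratio $\Lambda/c$ is the cutoff energy in units of $mc^2$. The small constant $\varepsilon_0$, the large constant $R_0$, and all constants denoted by $C$ or implicit in $O(\cdot)$ depend only on $\varphi_1$ and $\Omega$, unless we say otherwise.

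By scaling, the moments $\sigma_a=\int d\sigma\,(c|\bk|)^{-a}$ are proportional to $\Lambda^{2-a}c^{-1-a}$ for $a<2$. Together with $|\hat\varphi|\leq1$, this gives
\begin{equation}\label{eq:moments}
\sigma_{1/2}+\sigma_1\leq C\varepsilon\;,\qquad \sigma_0\sigma_1\leq C\varepsilon^2\;,\qquad
\int d\sigma\,e^{-c|\bk|t}\leq\frac{1}{\pi c^3t^2}\leq\frac{\varepsilon}{t^2}\;.
\end{equation}

We shall use some standard properties of $h_0=\frac12\bp^2+V$~\cite{Simon}. Its lowest eigenvalue $e_0$ is simple and is separated from the rest of the spectrum by a gap $\gamma$. The normalized ground state $\psi_0$ is positive, radial, bounded and exponentially decaying. The operator $e^{-h_0}$ maps $L^2$ to $L^\infty$. Finally, $\sup_x\EE_x\exp(-a\int_0^tV)<\infty$ for all $a,t>0$, where $\EE_x$ averages over Brownian paths starting at $x$. For hydrogen all these bounds, and $e_0<0$, are uniform in $\Lambda$. This is because $v\leq1/|\bx|$ and $h_0$ is norm-resolvent continuous on the compact range $1\leq\Lambda\leq\infty$.

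\section{Coulomb gauge and imaginary-time formulation}
\label{sec:time}

\subsection{The vacuum energy as a path integral}

We first keep each electron near its own nucleus. Set $L=R/8$, and let $E^L(R)$ and $E_1^L$ be the infima of the energy over states supported in $|\br_a|\leq L$. Appendix~\ref{app:walls} shows that these walls cost very little:
\begin{equation}\label{eq:walls}
|E^L(R)-E(R)|+|E_1^L-E_1|\leq Ce^{-R/C}\;.
\end{equation}

Denote the paths of $\br_A$ and $\br_B$ by $\bx(t)$ and $\by(t)$, with $0\leq t\leq T$. The measure for one bare atom is
\begin{equation}
\int d\WW\,F=\int d^3x\,\psi_0(x)\,\EE_x\Big[e^{-\int_0^T(V-e_0)dt}\,F\,\psi_0(\bx(T))\Big]\;,
\end{equation}
and we use the same symbol for the product of two copies. Define
\begin{equation}
\bJ_A(\bk,\nu)=\int_0^Te^{i\nu t+i\bk\cdot\bx}\circ d\bx\;,\qquad
d\mu=\frac{4\pi\hat\varphi^2}{\nu^2+c^2\bk^2}\,\frac{d^3k\,d\nu}{(2\pi)^4}\;,
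\end{equation}
and $\bJ_B$ likewise. The circle denotes a Stratonovich integral. For $\Pi\bJ$ it coincides with the It\^o integral.

We quote two results~\cite{Hir97,Hir00,Spohn}. The first is the Feynman-Kac formula. If $\Phi_0$ is the product of $\psi_0\otimes\psi_0$ and the photon vacuum, then
\begin{equation}
\langle\Phi_0|e^{-T(H_R-2e_0)}|\Phi_0\rangle=\int d\WW\,e^{-\cS_A-\cS_B-\cS_{AB}}\;,
\end{equation}
where
\begin{equation}\label{eq:actions}
\cS_a=\frac12\int d\mu\,|\Pi\bJ_a|^2-\sigma_0T\;,\qquad
\cS_{AB}=\int_0^TW\,dt+\int d\mu\,e^{i\bk\cdot\bR}\,\bJ_B^*\cdot\Pi\bJ_A\;.
\end{equation}
The second is positivity. In the Schr\"odinger representation of the field, the semigroup is positivity improving after conjugation by $i^{\mathcal N}$, where ${\mathcal N}$ is the photon number. This conjugation fixes the strictly positive vector $\Phi_0$.

To insert the walls, add a bounded continuous potential that vanishes for $|\br_A|,|\br_B|\leq L$ and is positive elsewhere, and let its strength tend to infinity. By monotone convergence, the path integral acquires the indicator $\chi$ that both paths stay inside the walls. The limiting semigroup still preserves positivity. Its matrix elements between vectors with $|\Phi|\leq{\rm const}\cdot\Phi_0$, which are dense, are therefore bounded by a constant times its expectation in $\Phi_0$. Hence
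\begin{equation}\label{eq:energy}
E^L(R)-2e_0=-\lim_{T\to\infty}\frac1T\log\int d\WW\,\chi\,e^{-\cS_A-\cS_B-\cS_{AB}}\;.
\end{equation}
The same formula, with one path and the action $\cS_A$, gives $E_1^L-e_0$.

\subsection{Bounds on connected correlation functions}
\label{ssec:bounds}

Divide the time interval into blocks $\Delta_i$ of length $\ell$. When $L=\infty$ we also allow the first and last blocks to have any length between $\ell$ and $2\ell$. Let $F$ be a function of the path (of one atom or of both) in a single block. We define a strong and a weak norm,
\begin{equation}
\|F\|_{\rm s}=\inf\big\{a:\ \sup_x\EE_x\,e^{|F|^2/a^2}\leq2\big\}\;,\qquad
\|F\|_{\rm w}=\sup_x\frac{(\EE_x|F|^{24})^{1/24}}{(1+|x|)^2}\;,
\end{equation}
where $x$ is the position at the start of the block. An It\^o integral with quadratic variation at most $a^2$ has strong norm at most $Ca$. The weak norm accommodates multipole moments.

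All our actions will be written in the form
\begin{equation}\label{eq:bilinear}
O=\sum_{i,j}O_{ij}\;,\qquad O_{ij}=\int\lambda_{ij}(d\xi)\,F_\xi\,G_\xi\;.
\end{equation}
Here $F_\xi$ depends on block $i$, $G_\xi$ depends on block $j$, and $\lambda_{ij}$ is a complex measure. We call the total variation of $\lambda_{ij}$ its mass. Given an even sequence $\eta_n$, we say that $O$ has \emph{strong size} $\eta$ if all $F_\xi,G_\xi$ have strong norm at most one and $\lambda_{ij}$ has mass at most $\eta_{i-j}$. \emph{Weak size} is defined in the same way with the weak norm.

For an action $\cS$, let $\langle\cdot\rangle$ be the normalized average with weight $d\WW\,\chi\,e^{-\cS}$. Semicolons denote connected parts. Appendix~\ref{app:cluster} proves that there are constants $\ell,L_0,\eta_*>0$ with the following property. Suppose that $L_0\leq L\leq\infty$, and that $\cS$, which may be complex, has strong size $\eta$ with
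\begin{equation}\label{eq:small}
\sum_n(1+|n|)^{1/2}\eta_n\leq\eta_*\;.
\end{equation}
Then the normalization does not vanish, and every $O$ of weak size $\zeta$ satisfies
\begin{equation}\label{eq:third}
|\langle O;O;O\rangle|\leq CT\Big(\sum_n\zeta_n\Big)^3\;.
\end{equation}
Moreover, there is a sequence $g_n$, determined by $\eta$ and with $\sum_ng_n\leq C$, such that for $F$ in block $i$ and $G$ in block $j$, both of weak norm at most one,
\begin{align}
|\langle F;G\rangle|&\leq(1+|i-j|)^{-1/2}\,g_{i-j}\;,\label{eq:two}\\
|\langle F;G\rangle-\langle F;G\rangle_{L=\infty}|&\leq L^{-1}g_{i-j}\;.\label{eq:twoL}
\end{align}
Finally, take one atom with $\cS=\cS_A$ and $L=\infty$. Then $\langle F;G\rangle$ has a limit $\langle F;G\rangle_{\rm st}$ as the two ends of the time interval recede, and
\begin{equation}\label{eq:twoT}
|\langle F;G\rangle-\langle F;G\rangle_{\rm st}|\leq(1+D_i)^{-1/2}g_{i-j}\;,
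\end{equation}
where $D_i$ is the distance from block $i$ to the nearer end block. The ends may recede through arbitrary real values, so the limit is invariant under all time translations.

Let us check that $\cS_A$ satisfies Eq.~(\ref{eq:small}). It\^o's formula cancels the term $\sigma_0T$ in Eq.~(\ref{eq:actions}) and leaves
\begin{equation}
\cS_A=\int_0^T{\mathbf Z}(t)\cdot d\bx(t)\;,\qquad
{\mathbf Z}(t)=\int d\sigma\,e^{i\bk\cdot\bx(t)}\int_0^te^{-c|\bk|(t-s)-i\bk\cdot\bx(s)}\,\Pi\,d\bx(s)\;,
\end{equation}
with ${\mathbf Z}$ real. Suppose first that $s\in\Delta_i$ and $t\in\Delta_j$ with $i<j$. For each $\bk$ and polarization, the integral factorizes into $e^{-c|\bk|\ell(j-i-1)}$ and two It\^o integrals. Each has quadratic variation at most $\min\{2\ell,1/(2c|\bk|)\}$. By Eq.~(\ref{eq:moments}), the mass is at most $C\sigma_1$ for adjacent blocks, and $C\varepsilon(j-i-1)^{-2}$ otherwise.

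Next let $Y$ be the term with $i=j$, and let ${\mathbf Z}_i$ be the part of ${\mathbf Z}$ with $s\in\Delta_i$. The triangle inequality gives $\|{\mathbf Z}_i(t)\|_{\rm s}\leq C\sigma_{1/2}\leq C\varepsilon$. The exponential martingale, the Schwarz inequality and Jensen's inequality in $t$ then give
\begin{equation}
\EE_x\,e^{\pm aY}\leq\Big(\EE_x\,e^{2a^2\int_{\Delta_i}{\mathbf Z}_i^2dt}\Big)^{1/2}\leq\sqrt2\qquad\text{for }0\leq a\leq1/(C\varepsilon)\;.
\end{equation}
Thus $Y$ is a product of two factors of modulus $|Y|^{1/2}$, each of strong norm at most $C\varepsilon^{1/2}$. Altogether,
\begin{equation}\label{eq:self}
\cS_A\text{ and }\cS_B\text{ have strong size }\;C\varepsilon\,(1+|n|)^{-2}\;.
\end{equation}

\subsection{The dressed polarizabilities}

For one atom, with the action $\cS_A$ and no walls, define
\begin{align}
\alpha_E(\nu)&=\lim_{T\to\infty}\frac1{3T}\Big\langle\Big|\int_0^Te^{i\nu t}\,\bx\,dt\Big|^2\Big\rangle\;,\nonumber\\
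\alpha_M(\nu)&=-\lim_{T\to\infty}\frac1{3T}\Big\langle\Big|\frac1{2c}\int_0^Te^{i\nu t}\,\bx\times d\bx\Big|^2\Big\rangle\;.\label{eq:alpha}
\end{align}
These are the responses of the dressed atom to uniform electric and magnetic fields at imaginary frequency. The minus sign appears because a magnetic field enters the imaginary-time action with a factor $i$.

To see that the limits exist, let $X(f)$ be a component of $\int f\,\bx\,dt$ or of $\frac12\int f\,\bx\times d\bx$. The measure is invariant under rotations and under $\bx\to-\bx$. Hence $X(f)$ has zero mean, and the six components are mutually uncorrelated. For $f$ supported in one block, the Schwarz and Burkholder inequalities give $\|X(f)\|_{\rm w}\leq C\|f\|_{L^2}$. Put $X_n^\nu=X(e^{i\nu t}1_{\Delta_n})$. By Eqs.~(\ref{eq:two}) and (\ref{eq:twoT}), the limits exist, and $\alpha_E$ and $-c^2\alpha_M$ equal the corresponding series
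\begin{equation}\label{eq:series}
\frac1\ell\sum_n\big\langle(X_0^\nu)^*;X_n^\nu\big\rangle_{\rm st}\;.
\end{equation}
This series converges uniformly, so both functions are bounded and continuous.

Equation~(\ref{eq:two}) also shows that $\langle X(f)^*X(f')\rangle_{\rm st}$ is a bounded form on $L^2({\mathbb R})$. It is translation invariant, hence a Fourier multiplier. The Fej\'er means of this multiplier converge to the series (\ref{eq:series}). Therefore $\alpha_E$ and $-\alpha_M$ are the spectral densities of the stationary electric and magnetic dipole moments.

We need three further properties:
\begin{align}
&0\leq\alpha_E\leq C\;,\qquad0\leq-c^2\alpha_M\leq C\;,\qquad\int\alpha_E\,d\nu\leq C\;,\label{eq:p1}\\
&|\alpha_E(\nu)-\alpha_E(0)|+c^2|\alpha_M(\nu)-\alpha_M(0)|\leq C|\nu|^{1/2}\;,\label{eq:p2}\\
&|\alpha_E(\nu)-\alpha_0(\nu)|\leq C\varepsilon\;,\qquad
\alpha_0(\nu)\equiv\frac23\langle\psi_0|\,\br\cdot\frac{h_0-e_0}{(h_0-e_0)^2+\nu^2}\,\br\,|\psi_0\rangle\;.\label{eq:p3}
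\end{align}
For the integral in Eq.~(\ref{eq:p1}), let $f$ approach a delta function, and use $\|\bx(t)\|_{\rm w}\leq C$ and Fatou's lemma. Equation~(\ref{eq:p2}) follows from Eq.~(\ref{eq:two}) and $\|X_n^\nu-X_n^0\|_{\rm w}\leq C|\nu|^{1/2}(1+|n|)^{1/2}$. For Eq.~(\ref{eq:p3}), replace $\cS_A$ by $z\cS_A$. The correlators are analytic and obey Eq.~(\ref{eq:two}) in a disk $|z|\leq1/(C\varepsilon)$. By Schwarz's lemma, their values at $z=1$ and $z=0$ differ by at most $C\varepsilon g_{i-j}$.

The gap and the Thomas-Reiche-Kuhn sum rule give
\begin{equation}\label{eq:bare}
\frac{\alpha_0(0)}{1+\nu^2/\gamma^2}\leq\alpha_0(\nu)\leq\frac1{\gamma^2+\nu^2}\;,\qquad
\alpha_0(0)\geq\frac49\langle\psi_0|\br^2|\psi_0\rangle^2\geq\frac1C\;.
\end{equation}
In particular, $\alpha_E(\nu)\geq1/C$ for $|\nu|\leq1$ once $\varepsilon_0$ is small.

The electric polarizability also has its usual operator meaning, although we shall not need it. The dressed atom has a ground state~\cite{GLL}, which by positivity is unique and overlaps the bare one. Receding ends project onto that state. Thus $\alpha_E$ is given by the formula for $\alpha_0$, with $H_1$, $E_1$ and the dressed ground state in place of $h_0$, $e_0$ and $\psi_0$.

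\section{Including retardation to all orders}
\label{sec:ret}

\noindent\textbf{Notation.} From here on $T$ is a multiple of $\ell$. The two regimes are handled together by means of
\begin{equation}
\kappa=\min\{1,c/R\}\;,\qquad\kappa_n=\kappa\,(1+\kappa|n|)^{-4}\;.
\end{equation}
We have $\kappa\geq1/R$, $\sum_n\kappa_n\leq C$ and $\sum_n(1+|n|)^{1/2}\kappa_n\leq CR^{1/2}$.

\subsection{Multipolar form of the interatomic action}

The time integral of the transverse kernel in $\cS_{AB}$ decays only as $1/R$. We now replace $\cS_{AB}$ by an equivalent action whose kernel is of order $R^{-3}$. Introduce the polarization and the magnetization of a path,
\begin{equation}
\bP(\bk,t)=\int_0^1du\,e^{iu\bk\cdot\bx}\,\bx\;,\qquad
d\bM(\bk,t)=\frac1c\int_0^1du\,u\,e^{iu\bk\cdot\bx}\,\bx\times\circ\,d\bx\;.
\end{equation}
The chain rule and the identity $e^{i\bk\cdot\bx}=\int_0^1du\,(1+iu\bk\cdot\bx)e^{iu\bk\cdot\bx}$ give $e^{i\bk\cdot\bx}\circ d\bx=d\bP-ic\,\bk\times d\bM$. Write $\bP_a$ and $\bM_a$ for the integrals of $e^{i\nu t}\bP\,dt$ and $e^{i\nu t}d\bM$ over $[0,T]$, for atom $a$. Then
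\begin{equation}
\bJ_a=-i(\nu\bP_a+c\,\bk\times\bM_a)+{\mathbf b}_a\;,\qquad
{\mathbf b}_a=e^{i\nu T}\bP(\bk,T)-\bP(\bk,0)\;.
\end{equation}
Since $e^{i\bk\cdot\bx}-1=i\bk\cdot\bP(\bk,t)$, the Coulomb term is
\begin{equation}
\int_0^TW\,dt=\int d\mu\,e^{i\bk\cdot\bR}\,(\nu^2+c^2\bk^2)\,\bP_B^*\cdot(1-\Pi)\bP_A\;.
\end{equation}
Adding the transverse term $\nu^2\Pi$, the matrix between the two polarizations becomes $(\nu^2+c^2\bk^2)-c^2\bk^2\Pi$. Its first part is a contact interaction, proportional to $(\varphi*\varphi)(\bR+u\bx-u'\by)$ with $0\leq u,u'\leq1$. This vanishes inside the walls. There we obtain $\cS_{AB}=\cS_I+\cS_\partial$, with
\begin{align}
\cS_I=\int d\mu\,e^{i\bk\cdot\bR}\Big\{&c^2\big[(\bk\times\bM_B^*)\cdot(\bk\times\bM_A)-(\bk\times\bP_B^*)\cdot(\bk\times\bP_A)\big]\nonumber\\
&+c\nu\big[\bP_B^*\cdot(\bk\times\bM_A)+(\bk\times\bM_B^*)\cdot\bP_A\big]\Big\}\;,\label{eq:SI}\\
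\cS_\partial=\int d\mu\,e^{i\bk\cdot\bR}\Big\{&{\mathbf b}_B^*\cdot\Pi\bJ_A+\bJ_B^*\cdot\Pi{\mathbf b}_A-{\mathbf b}_B^*\cdot\Pi{\mathbf b}_A\Big\}\;.
\end{align}
Both are real, by the symmetry $(\bk,\nu)\to(-\bk,-\nu)$.

The boundary term does not affect the energy. In this paragraph $C'$ may depend on every parameter except $T$. After the $\nu$ integration, $|\cS_\partial|$ is bounded by $4L^2\sigma_0$ plus four terms of the form
\begin{equation}
L\int d\sigma\,\Big|\int_0^Te^{-c|\bk|t+i\bk\cdot\bx}\,\Pi\,d\bx\Big|\;,
\end{equation}
possibly with $T-t$ in place of $t$ in the damping factor, or $\by$ in place of $\bx$. Since $\sigma_{1/2}<\infty$, these have Gaussian tails under Wiener measure, uniformly in $T$ and in the starting points.

The density in Eq.~(\ref{eq:energy}) relative to Wiener measure is at most $e^{C'T}$, because $V$ and $W$ are bounded below and the total photon action is at least $-2\sigma_0T$. The paths with $|\cS_\partial|>T^{2/3}$ therefore contribute at most $\exp(C'T-T^{4/3}/C')$, whether or not $\cS_\partial$ is removed from the action. The whole integral is at least $e^{-C'T}$ for large $T$. Removing $\cS_\partial$ thus changes its logarithm by at most $T^{2/3}+1$, and we may replace $\cS_{AB}$ by $\cS_I$ in Eq.~(\ref{eq:energy}).

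\subsection{Size of the interatomic action}

The Fourier transform of $c^2d\mu$ is $\varphi*\varphi*{\mathcal G}$, where
\begin{equation}
{\mathcal G}({\mathbf z},t)=\frac{c}{\pi({\mathbf z}^2+c^2t^2)}\;.
\end{equation}
In position space, Eq.~(\ref{eq:SI}) therefore couples the sources $d\Sigma=(\bP\,dt,d\bM)$ of the two atoms through a $6\times6$ matrix ${\mathcal K}({\mathbf z},t)$, smeared with $\varphi*\varphi$. The entries of ${\mathcal K}$ are combinations of second derivatives of ${\mathcal G}$ with respect to $({\mathbf z},ct)$.

Inside the walls, only the region $|{\mathbf z}-\bR|\leq R/4+2\leq R/2$ is sampled. Multiply ${\mathcal K}$ by a fixed smooth function of $({\mathbf z}-\bR)/R$ that equals one on this region and vanishes for $|{\mathbf z}-\bR|\geq3R/4$. By homogeneity, a Fourier transformation gives
\begin{equation}
{\mathcal K}({\mathbf z},t)=\frac c{R^4}\int d^3q\,e^{i\bq\cdot({\mathbf z}-\bR)/R}\,{\mathcal F}(\bq,ct/R)\qquad\text{for }|{\mathbf z}-\bR|\leq R/2\;,
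\end{equation}
with $|{\mathcal F}(\bq,\tau)|+|\partial_\tau{\mathcal F}(\bq,\tau)|\leq C(1+|\bq|)^{-8}(1+|\tau|)^{-4}$. The integrals over the two independent Brownian paths depend only on the kernel in the region sampled. Hence, inside the walls,
\begin{equation}\label{eq:separated}
\cS_I=\int d^3q\,\hat\varphi(\bq/R)^2\iint d\Sigma_B^*(\bq/R,s)\cdot\frac c{R^4}\,{\mathcal F}\Big(\bq,\frac{c(t-s)}R\Big)\,d\Sigma_A(\bq/R,t)\;.
\end{equation}
Replacing $\bq/R$ by zero in $\hat\varphi$ and in the sources defines the dipole part,
\begin{equation}
\cS_{\rm dip}=\iint d\Sigma_B(0,s)\cdot{\mathcal K}(\bR,t-s)\,d\Sigma_A(0,t)\;,\qquad
d\Sigma_A(0,t)=\Big(\bx\,dt,\ \frac{\bx\times d\bx}{2c}\Big)\;.
\end{equation}

We now bring Eq.~(\ref{eq:separated}) to the form (\ref{eq:bilinear}), with $F_\xi$ belonging to atom $A$ and $G_\xi$ to atom $B$. The elementary factors are the components of
\begin{equation}\label{eq:elementary}
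\bP(\bk,t)\qquad\text{and}\qquad c\int_{\Delta_i}f(t)\,d\bM(\bk,t)\;,\quad|f|\leq1\;.
\end{equation}
Their integrands are bounded by $|\bx|$, and differ from their values at $\bk=0$ by at most $|\bk||\bx|^2$. The It\^o correction in $c\,d\bM$ is at most $|\bk||\bx|\,dt$. These factors therefore have weak norm at most $C(1+|\bk|)$, and differ from their values at $\bk=0$ by at most $C|\bk|$ in that norm. We may also multiply them by the indicator that the path stays inside the walls during the block, which changes nothing in the presence of $\chi$. Stopping the It\^o integrals at the wall then shows that their strong norm is at most $CL(1+|\bk|)$.

It remains to bound the masses. Fix $\bq$ and $n=i-j$, and let $\phi(t)$ be an entry of $cR^{-4}{\mathcal F}(\bq,ct/R)$. We suppress the factor $(1+|\bq|)^{-8}$. There are three kinds of entries.
\begin{itemize}
\item For two electric sources, the mass is $\int_{\Delta_i}dt\int_{\Delta_j}ds\,|\phi(t-s)|$. If $c\leq R$, bounding $\phi$ by its supremum gives $CR^{-3}\kappa_n$. If $c>R$, the same holds for $|n|\geq2$, and for $|n|\leq1$ we use $\int|\phi|\leq CR^{-3}$.
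\item For one electric and one magnetic source, we integrate over the time of the electric one and absorb $\phi$ into $f$. The mass is at most $(\ell/c)\sup|\phi|$.
\item For two magnetic sources, we cut $\phi$ off smoothly outside $|t-n\ell|\leq\ell$ and expand it in the exponentials $e^{i\nu(t-s)}$. The mass is at most $Cc^{-2}\sup(|\phi|+|\phi'|)$.
\end{itemize}
The suprema in the last two cases are over $|t-n\ell|\leq2\ell$. Both masses are at most $CR^{-4}(1+\kappa|n|)^{-4}\leq CR^{-3}\kappa_n$. Integrating over $\bq$, and using $|1-\hat\varphi(\bk)^2|\leq2|\bk|$, we conclude:
\begin{equation}\label{eq:sizes}
\begin{array}{ll}
\cS_I&\text{has strong size }CR^{-1}\kappa_n\text{ inside the walls,}\\[2pt]
\cS_I,\ \cS_{\rm dip}&\text{have weak size }CR^{-3}\kappa_n\;,\\[2pt]
\cS_I-\cS_{\rm dip}\quad&\text{has weak size }CR^{-4}\kappa_n\;.
\end{array}
\end{equation}

\subsection{The interaction energy}

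Let $\langle\cdot\rangle_\theta$ be the average with the walls and the action $\cS_A+\cS_B+\theta\cS_I$, for $0\leq\theta\leq1$. By Eqs.~(\ref{eq:self}) and (\ref{eq:sizes}), the sum in Eq.~(\ref{eq:small}) is at most $C(\varepsilon+R^{-1/2})$. The bounds of Sec.~\ref{ssec:bounds} thus apply for small $\varepsilon_0$ and large $R_0$. At $\theta=0$ the two dressed atoms are independent, so Taylor's formula in $\theta$ gives
\begin{equation}
E^L(R)-2E_1^L=\lim_{T\to\infty}\frac1T\Big[\langle\cS_I\rangle_0-\frac12\langle\cS_I;\cS_I\rangle_0+\frac12\int_0^1d\theta\,(1-\theta)^2\langle\cS_I;\cS_I;\cS_I\rangle_\theta\Big]\;.
\end{equation}
By Eqs.~(\ref{eq:third}) and (\ref{eq:sizes}), the last term contributes $O(R^{-9})$. This controls everything beyond the second cumulant, which is the step assumed in Refs.~\cite{MS1,MS2}.

The first term vanishes. By rotational invariance, $\langle\bP_a\rangle_0$ and $\langle\bM_a\rangle_0$ are parallel to $\bk$. Equation~(\ref{eq:SI}) then averages to zero over either path, with the other held fixed. The same is true of $\cS_{\rm dip}$, since the mean dipole moments vanish.

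In both actions we may consequently subtract from each $F_\xi$ and $G_\xi$ its mean. If $O$ and $O'$ are linear combinations of $\cS_I$ and $\cS_{\rm dip}$, with weak sizes $\zeta$ and $\zeta'$, we get
\begin{equation}\label{eq:variance}
\langle OO'\rangle_0=\sum_{i,j,i',j'}\iint\lambda_{ij}(d\xi)\,\lambda'_{i'j'}(d\xi')\,\langle F_\xi;F'_{\xi'}\rangle\,\langle G_\xi;G'_{\xi'}\rangle\;,
\end{equation}
where only one-atom correlators appear. By Eq.~(\ref{eq:two}),
\begin{equation}
|\langle OO'\rangle_0|\leq\sum_{i,j,i',j'}\zeta_{i-j}\,\zeta'_{i'-j'}\,g_{i-i'}\,g_{j-j'}\leq CT\Big(\sum_n\zeta_n\Big)\sup_n\zeta'_n\;.
\end{equation}
The supremum is where retardation enters: $\sup_n\kappa_n=\kappa$ supplies the additional factor $c/R$ at long distances.

Taking $O=\cS_I-\cS_{\rm dip}$ and $O'=\cS_I+\cS_{\rm dip}$, we find
\begin{equation}
\langle\cS_I^2\rangle_0=\langle\cS_{\rm dip}^2\rangle_0+O(T\kappa R^{-7})\;.
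\end{equation}
Now apply Eq.~(\ref{eq:variance}) to $\langle\cS_{\rm dip}^2\rangle_0$. By Eq.~(\ref{eq:twoL}), removing the walls costs another $O(T\kappa R^{-7})$. By Eq.~(\ref{eq:twoT}), passing to the stationary correlators costs $O(T^{1/2})$.

What remains is the squared Hilbert-Schmidt norm of ${\mathcal D}^{1/2}1_T{\mathcal K}1_T{\mathcal D}^{1/2}$ on $L^2({\mathbb R};{\mathbb C}^6)$. Here ${\mathcal K}$ is convolution with ${\mathcal K}(\bR,t)$, $1_T$ is the indicator of $[0,T]$, and ${\mathcal D}$ is the Fourier multiplier ${\rm diag}(\alpha_E,-\alpha_M)$. One of the two indicators may be dropped, because the squared norm of $1_T{\mathcal K}(1-1_T)$ is $\int|{\mathcal K}(\bR,t)|^2\min\{|t|,T\}\,dt=o(T)$. The other indicator produces a Fej\'er kernel in frequency. After division by $T$, the limit is
\begin{equation}\label{eq:trace}
\int_{-\infty}^\infty\frac{d\nu}{2\pi}\,{\rm tr}\big[{\mathcal D}(\nu)\,\tilde{\mathcal K}(\nu)\,{\mathcal D}(\nu)\,\tilde{\mathcal K}(\nu)^\dagger\big]\;.
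\end{equation}

The time transform $\tilde{\mathcal K}$ is read from Eq.~(\ref{eq:SI}), by letting $\bk\to-i\nabla$ act on $\tilde{\mathcal G}=e^{-\rho}/R$, where $\rho\equiv|\nu|R/c$:
\begin{equation}
\tilde{\mathcal K}=\begin{pmatrix}I&N\\-N&-I\end{pmatrix}\;,\qquad
I^{ij}=(\delta^{ij}\nabla^2-\partial^i\partial^j)\tilde{\mathcal G}\;,\qquad
N^{ij}=-\frac{i\nu}c\,\epsilon^{ilj}\partial^l\tilde{\mathcal G}\;.
\end{equation}
The matrix $R^3e^\rho I$ has the eigenvalue $-2(1+\rho)$ along $\bR$, and the double eigenvalue $1+\rho+\rho^2$ across it. Thus ${\rm tr}\,I^2=2R^{-6}e^{-2\rho}f_1(\rho)$ and ${\rm tr}\,NN^\dagger=2R^{-6}e^{-2\rho}f_2(\rho)$, with
\begin{equation}
f_1(\rho)=\rho^4+2\rho^3+5\rho^2+6\rho+3\;,\qquad f_2(\rho)=\rho^2(1+\rho)^2\;.
\end{equation}
Multiplying Eq.~(\ref{eq:trace}) by $-\frac12$, we obtain
\begin{equation}\label{eq:Edip}
E_{\rm dip}(R)=-\frac1{\pi R^6}\int_0^\infty d\nu\,e^{-2\rho}\Big[\big(\alpha_E^2(\nu)+\alpha_M^2(\nu)\big)f_1(\rho)-2\alpha_E(\nu)\alpha_M(\nu)f_2(\rho)\Big]\;.
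\end{equation}
This has the form known from two-photon exchange~\cite{FS,Buhmann}, now with the exact polarizabilities (\ref{eq:alpha}).

Each term in the bracket is nonnegative. Keeping only $\nu\leq\kappa$ shows that $|E_{\rm dip}|\geq\kappa R^{-6}/C$. The errors collected above, including Eq.~(\ref{eq:walls}), are all $O(\kappa R^{-7})$. We have proved the following.

\medskip
\noindent\textbf{Main result.} \emph{For two hydrogen atoms or two harmonic atoms with the Hamiltonian (\ref{eq:H}), there are positive constants $\varepsilon_0$, $R_0$ and $C$, depending only on $\varphi_1$ and $\Omega$, such that throughout the range (\ref{eq:range})}
\begin{equation}\label{eq:main}
\Big|\frac{E_I(R)}{E_{\rm dip}(R)}-1\Big|\leq\frac CR\;.
\end{equation}

\subsection{Short and long distances}

For $R\geq c$, we insert Eq.~(\ref{eq:p2}) into Eq.~(\ref{eq:Edip}). Since $\int_0^\infty e^{-2\rho}f_1\,d\rho=23/4$ and $\int_0^\infty e^{-2\rho}f_2\,d\rho=7/4$, we find
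\begin{equation}\label{eq:CP}
E_I(R)=-\frac c{4\pi R^7}\Big[23\big(\alpha_E^2(0)+\alpha_M^2(0)\big)-14\,\alpha_E(0)\alpha_M(0)\Big]\Big[1+O\big(\sqrt{c/R}\,\big)\Big]\;.
\end{equation}
The first bracket is strictly positive. This is the Casimir-Polder law at fixed $c$ and $\Lambda$. Its magnetic coefficients are those of Ref.~\cite{FS}, and not the modified ones of Ref.~\cite{MS1}.

We can also compare the exact energy with the fourth-order expression
\begin{equation}
E^{(4)}(R)=-\frac1{\pi R^6}\int_0^\infty d\nu\,e^{-2\rho}\,\alpha_0^2(\nu)\,f_1(\rho)\;.
\end{equation}
For the oscillator, $\alpha_0=1/(\nu^2+\Omega^2)$, and this is the retarded result of Ref.~\cite{SF}. Equations~(\ref{eq:p1}) and (\ref{eq:bare}) give $\int(\alpha_E+\alpha_0)e^{-2\rho}f_1\,d\nu\leq C\kappa$. By Eq.~(\ref{eq:p3}), replacing $\alpha_E^2$ by $\alpha_0^2$ therefore changes the integral in Eq.~(\ref{eq:Edip}) by at most $C\varepsilon\kappa$. The magnetic terms contribute at most $C(c^{-2}\kappa+c^{-3}/R)\leq C\varepsilon\kappa$. Hence, throughout the range (\ref{eq:range}),
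\begin{equation}\label{eq:fourth}
E_I(R)=E^{(4)}(R)\,\big[1+O(R^{-1}+\varepsilon)\big]\;.
\end{equation}
Since $|e^{-2\rho}f_1(\rho)-3|\leq C\rho^2$, this gives London's law for $R_0\leq R\leq c$:
\begin{equation}
E_I(R)=-\frac3{\pi R^6}\int_0^\infty\alpha_0^2\,d\nu\;\Big[1+O\big(R^{-1}+\varepsilon+R^2/c^2\big)\Big]\;.
\end{equation}

Finally, consider hydrogen in any limit in which $R\to\infty$, $\Lambda\to\infty$ and $\Lambda/c\to0$. The error in Eq.~(\ref{eq:fourth}) vanishes, and $\alpha_0$ tends to the polarizability of the point-charge atom. The exact energy is then asymptotic to the crossover function of Ref.~\cite{MS2}. This proves the London, crossover and Casimir-Polder scaling limits conjectured there, for such cutoffs. For the cutoff used in that conjecture, a fixed multiple of $mc^2$, we obtain them only when the multiple is small, and only up to the relative error $O(\varepsilon)$. Equations~(\ref{eq:main}) and (\ref{eq:CP}) contain no such error.

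\section{Conclusions}
\label{sec:conc}

We have shown that the correlation-function formula for the van der Waals energy describes the exact ground state of nonrelativistic QED, once the polarizabilities of the dressed atom are used. Harmonic binding, the dipole approximation and truncation at fourth order are all unnecessary. One error bound covers the London regime, the crossover and the Casimir-Polder regime.

The proof treats identical one-electron atoms without spin. It requires $\Lambda/c$ to be below a constant that we have not computed, so we make no claim for a particular numerical value of the fine-structure constant. Arbitrary cutoffs, spin and many-electron atoms are not covered.

\appendix

\section{Energy cost of the walls}
\label{app:walls}

We prove Eq.~(\ref{eq:walls}) with an exponential weight, a method applied to QED in Ref.~\cite{Griesemer}. Let $H_{\rm el}$ be $H_R$ without the radiation field.

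\medskip
\noindent\textbf{Comparison with $H_{\rm el}$.} For one electron, let ${\mathbf a}$ be the annihilation part of $\boldsymbol{\mathcal A}/c$. In a normalized state $\Phi$ we have $\|{\mathbf a}\Phi\|^2\leq2\sigma_1\langle H_{\rm EM}\rangle$ and $\|{\mathbf a}^\dagger\Phi\|^2=\|{\mathbf a}\Phi\|^2+2\sigma_0$. Expanding the normal-ordered square, the kinetic energy of that electron is at least
\begin{align}
&\tfrac12\|\bp\Phi\|^2-\big(2\|\bp\Phi\|+\sqrt{2\sigma_0}\big)\|{\mathbf a}\Phi\|\nonumber\\
&\qquad\geq\tfrac12\|\bp\Phi\|^2-\tfrac12\langle H_{\rm EM}\rangle-\sigma_1\big(2\|\bp\Phi\|+\sqrt{2\sigma_0}\big)^2\;.
\end{align}
Hardy's inequality gives $\bp_A^2+\bp_B^2\leq C(H_{\rm el}+C)$. With Eq.~(\ref{eq:moments}), it follows that
\begin{equation}\label{eq:compare}
H_R\geq(1-C\varepsilon)H_{\rm el}-C\varepsilon\;.
\end{equation}
In the other direction, the trial state $\Phi_0$ gives $E(R)\leq2e_0+o(1)$ as $R\to\infty$, uniformly in $\Lambda$ and $c$.

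\medskip
\noindent\textbf{The barrier.} Let $d$ be the distance in ${\mathbb R}^6$ from $(\br_A,\br_B)$ to the set of wells. For oscillators this set is the point $(0,0)$. For hydrogen it also contains $(-\bR,\bR)$, where the electrons are exchanged. We claim that there are constants $\delta_0,L_1>0$ such that $H_{\rm el}\geq2e_0+3\delta_0$ on states supported in $d\geq L_1$, whenever $R\geq2L_1$.

For oscillators this follows from $H_{\rm el}\geq V(\br_A)+V(\br_B)-C$. For hydrogen, use a smooth partition of unity, at a cost $C/L_1^2$. In each piece, each electron is either within $L_1/2$ of a nucleus or farther than $L_1/4$ from both. The pieces with one electron near each nucleus do not meet $d\geq L_1$. If an electron is far from both nuclei, the energy is at least $e_0-C/L_1$, and $e_0>2e_0$. If both electrons are near the same nucleus, the energy is at least
\begin{equation}
\inf{\rm spec}\big[h_0\otimes1+1\otimes h_0+v(\br-\br')\big]-C/L_1\;.
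\end{equation}
This infimum exceeds $2e_0$, because $2e_0$ is an isolated simple eigenvalue without the repulsion, and $v>0$. The excess is uniform in $\Lambda$ by continuity and compactness. The claim follows for large $L_1$.

By Eq.~(\ref{eq:compare}), $H_R-E(R)\geq\delta_0$ on the same states, for small $\varepsilon_0$ and large $R_0$.

\medskip
\noindent\textbf{Decay.} Take normalized states $\Psi$ with $\|(H_R-E(R))\Psi\|\to0$. For a real, bounded, Lipschitz function $f(\br_A,\br_B)$, the localization identity gives
\begin{equation}\label{eq:IMS}
\langle f\Psi|H_R-E(R)|f\Psi\rangle=\tfrac12\big\||\nabla f|\Psi\big\|^2+o(1)
\end{equation}
along this sequence. First choose $f=\vartheta(d)\,e^{\beta_0\min\{d,R\}}$. Here $\beta_0^2=\delta_0/2$, and $\vartheta$ rises from zero at $L_1$ to one at $2L_1$. Since $\frac12|\nabla f|^2\leq\beta_0^2f^2+C$, the barrier gives $\|f\Psi\|^2\leq C+o(1)$. The probability of $d\geq R/16$ is thus at most $Ce^{-\beta_0R/8}+o(1)$.

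Next, for each well, let $f$ equal one within distance $R/16$ and vanish beyond $R/8$. The left side of Eq.~(\ref{eq:IMS}) is then at least $[E^L(R)-E(R)]\|f\Psi\|^2$. For the second hydrogen well, this uses the invariance of $H_R$ under exchange of the electrons. Summing over the wells gives $0\leq E^L(R)-E(R)\leq Ce^{-\beta_0R/8}$. The proof for one atom is the same, with a single well.

\section{Connected correlation functions from a cluster expansion}
\label{app:cluster}

We prove the statements of Sec.~\ref{ssec:bounds}. The path lies in ${\mathbb R}^3$ or ${\mathbb R}^6$. Let $U$ be the sum of $V-e_0$ over the atoms, and let $\psi$ be the product of their ground states. A function $F$ of the path in one block defines an operator $(\hat Ff)(x)=\EE_x[e^{-\int U}Ff(x')]$, where $x'$ is the endpoint. The Schwarz inequality bounds its norm on $L^2$:
\begin{equation}\label{eq:opnorm}
\|\hat F\|\leq\sup_x\big(\EE_x\big[e^{-2\int U}|F|^2\big]\big)^{1/2}\;.
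\end{equation}
We write $\chi=\prod_i\chi_i$, with one factor for each block. Let $\delta>0$ be a small numerical constant, fixed below.

\medskip
\noindent\textbf{Choice of the block length.} Let $K^L$ be the kernel of $\hat\chi_i$, and set $Q^L(x,x')=K^L(x,x')-\psi(x)\psi(x')$. Since $0\leq K^L\leq K^\infty$, we have pointwise
\begin{equation}
|Q^L|\leq Q^\infty+2\min\big\{\psi(x)\psi(x'),\ |Q^\infty|+K^\infty-K^L\big\}\;.
\end{equation}
The operator $Q^\infty$ has norm $e^{-\gamma\ell}$. Its kernel is bounded by $Ce^{-\gamma\ell}$, because the semigroup maps $L^2$ to $L^\infty$. For fixed $\ell$, the difference $K^\infty-K^L$ tends to zero pointwise as $L\to\infty$. For hydrogen it is dominated by the same difference for the point Coulomb potential.

By dominated convergence, the minimum above has small Hilbert-Schmidt norm if we take first $\ell$ and then $L_0$ large, uniformly in $\Lambda$. We fix them so that the operator with kernel $|Q^L|$ has norm at most $\delta$ for $L\geq L_0$. For $L=\infty$ the same bound holds for the longer end blocks.

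For $0<\beta\leq1$, put $\omega=(1+\beta|x-x'|)^{12}$. By convexity,
\begin{equation}
|Q^L|\,\omega\leq|Q^L|+\beta\,\big[K^\infty+\psi(x)\psi(x')\big](1+|x-x'|)^{12}\;.
\end{equation}
The last kernel defines a bounded operator. We fix $\beta$ so that $|Q^L|\omega$ has norm at most $2\delta$.

\medskip
\noindent\textbf{Polymers.} Consider up to three functionals $O^a$ of weak size $\zeta$, normalized by $\sum_n\zeta_n=1$. Their connected correlation is the mixed first derivative at $z=0$ of the logarithm of
\begin{equation}\label{eq:gen}
\int d\WW\,\chi\,\prod_{i,j}\big[1+(e^{-\cS_{ij}}-1)\big]\prod_a\Big(1+z_a\sum_{i,j}O^a_{ij}\Big)\;.
\end{equation}
Expand the products. Call a factor $e^{-\cS_{ij}}-1$ an ordinary bond, and a factor $z_aO_{ij}^a$ a marked bond. A bond with $i=j$ is a loop. A block touched by a bond is \emph{active}. In every other block, integrate out the interior of the path and split $K^L=\psi\psi+Q^L$. This makes the block either \emph{empty} or a \emph{$Q$-block}.

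Join two nonempty blocks if they are adjacent or share a bond, and call the connected components polymers. Empty blocks cut the path integral into independent pieces, so each term factorizes over its polymers. Let $w_z(\Gamma)$ be the sum of all connected terms on a set $\Gamma$ of blocks, with each mark used at most once. Up to terms containing some $z_a^2$, Eq.~(\ref{eq:gen}) equals
\begin{equation}
\Xi(z)=\sum_{\{\Gamma_l\}}\prod_lw_z(\Gamma_l)\;,
\end{equation}
where the $\Gamma_l$ are at mutual distance at least two. We may therefore differentiate $\log\Xi$ instead.

\medskip
\noindent\textbf{Bound on the weights.} In each connected term, select a spanning tree of every component of the bond graph, and one loop if that component is a single block. Select all the marked bonds as well. There are then at least half as many selected bonds as active blocks. Complete the spanning trees to a tree ${\mathcal T}$ on $\Gamma$, using pairs of adjacent blocks. Let $d_i$ be the degrees of ${\mathcal T}$.

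Take absolute values, including those of the kernels $Q^L$, and sum over the unselected bonds. We use $|e^{-s}-1|\leq|s|e^{|s|}$ and $1+|e^{-s}-1|\leq e^{|s|}$. This leaves $|\cS_{ij}|$ for each selected ordinary bond, and one overall factor $\exp\sum|\cS_{ij}|$, with the sum over active $i,j$.

Now apply $|FG|\leq\frac12(|F|^2+|G|^2)$ everywhere. The exponential is bounded by a product of factors $e^{Y_i}$, each depending on one active block. If $\eta_*\leq1/12$, convexity gives $\EE_xe^{12Y_i}\leq2$. Each selected bond is bounded by $\eta_{i-j}$ or $|z_a|\zeta_{i-j}$, times an average of squares of one-block functions. Under these averages the integrand is a product over blocks.

A square coming from a marked bond is $(1+|x|)^4$ times a function whose $L^{12}(\EE_x)$ norm is at most one. Consider a maximal run of consecutive blocks of $\Gamma$, with junction points $x_0,x_1,\ldots$. In it,
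\begin{equation}
1+|x_k|\leq\beta^{-1}(1+|x_0|)\prod_l(1+\beta|x_l-x_{l-1}|)\;.
\end{equation}
There are at most three growth factors. We can therefore replace them by a factor $\omega$ in every block and a power of $1+|x_0|$. That power is absorbed by $\psi(x_0)$. The cost is a constant $C_1$ for each marked bond.

Each run is now bounded by a product of operator norms. A $Q$-block gives $2\delta$. For an active block, use Eq.~(\ref{eq:opnorm}) and H\"older's inequality with six factors in $L^{12}$. They are $\omega e^{-\int U}$, $e^{Y_i}$, up to three marked squares, and the product of the $k\leq d_i+1$ ordinary squares. The last has norm at most $[2\,(12k)!]^{1/12}\leq2\cdot12^k\,k!$. An active block thus gives at most $C_2\,24^{d_i}\,d_i!$.

Choose $\eta_*\leq1/12$ with $C_2\eta_*^{1/2}\leq\delta$, and take $|z_a|\leq r\equiv\eta_*/C_1$. Every selected bond then supplies a factor $\eta_*$, so every block of $\Gamma$ carries a factor $\delta$.

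It remains to count the choices for given $\Gamma$ and ${\mathcal T}$. There are at most $4^{|\Gamma|}$ ways to choose the active blocks and the selected ordinary loops. The marked bonds outside ${\mathcal T}$, summed over their positions, give at most $(1+|\Gamma|)^3$. Summing over the type and orientation of an edge of ${\mathcal T}$ gives
\begin{equation}\label{eq:b}
b_n=\delta_{|n|,1}+2\eta_n/\eta_*+6\zeta_n\;,\qquad\sum_nb_n\leq10\;.
\end{equation}
Hence, with a numerical constant $C_0$,
\begin{equation}\label{eq:majorant}
|w_z(\Gamma)|\leq\bar w(\Gamma)\equiv(C_0\delta)^{|\Gamma|}\sum_{\mathcal T}\prod_{i\in\Gamma}d_i!\prod_{\{i,j\}\in{\mathcal T}}b_{i-j}\;.
\end{equation}
These estimates also show that all the terms in the expansion are absolutely integrable.

By Cayley's formula, there are $(k-2)!/\prod_i(d_i-1)!$ trees on $k\geq2$ labeled points with given degrees. It follows that $\sum_{\mathcal T}\prod_id_i!\leq8^k(k-2)!$. Summing over positions from the leaves inward, and dividing by the $(k-1)!$ labelings, we get
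\begin{equation}\label{eq:treesum}
\sum_{\Gamma\ni0,\ |\Gamma|=k}\bar w(\Gamma)\leq(80\,C_0\delta)^k\;.
\end{equation}

\medskip
\noindent\textbf{Summation.} We use the following form of the Koteck\'y-Preiss theorem~\cite{KP,Ueltschi}. Suppose that $\sum_{\Gamma\ni i}|w(\Gamma)|e^{|\Gamma|}\leq1/3$ for every $i$. Then $\Xi\neq0$, and
\begin{equation}\label{eq:KP}
\log\Xi=\sum_{\mathcal C}u({\mathcal C})\prod_{\Gamma\in{\mathcal C}}w(\Gamma)\;,\qquad
\sum_{{\mathcal C}\ni i}|u({\mathcal C})|\prod_{\Gamma\in{\mathcal C}}|w(\Gamma)|\leq\frac13\;.
\end{equation}
Here a cluster ${\mathcal C}$ is a finite sequence of polymers, connected through overlap or adjacency, and ${\mathcal C}\ni i$ means that it covers block $i$. The Ursell coefficients $u({\mathcal C})$ do not depend on the weights.

We fix $\delta$ so that $\sum_{k\geq1}(640\,e\,C_0\delta)^k\leq1/3$. The hypothesis then holds, and $|\log\Xi(z)|\leq T/\ell$ for $|z_a|\leq r$. Cauchy's estimate gives Eq.~(\ref{eq:third}).

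For the two-point function, take $O^1=F$ and $O^2=G$, regarded as loops on blocks $i$ and $j$. No marked bond then lies in ${\mathcal T}$, so we omit $\zeta_n$ from Eq.~(\ref{eq:b}). By Eq.~(\ref{eq:small}), $\sum_n(1+|n|)^{1/2}b_n\leq10$. Also, $2+\diam\Gamma\leq2\prod_{\{k,l\}\in{\mathcal T}}(1+|k-l|)$. The derivation of Eq.~(\ref{eq:treesum}) therefore shows that the hypothesis holds even for the weights $\bar w(\Gamma)\,4^{|\Gamma|}(2+\diam\Gamma)^{1/2}$.

Put $\|{\mathcal C}\|=\sum_{\Gamma\in{\mathcal C}}|\Gamma|$. Then $\|{\mathcal C}\|^2\leq4^{\|{\mathcal C}\|}$ and $1+\diam{\mathcal C}\leq\prod_{\Gamma\in{\mathcal C}}(2+\diam\Gamma)$. By Eq.~(\ref{eq:KP}), the sequence
\begin{equation}
g_n=C\sum_{{\mathcal C}\ni0,n}|u({\mathcal C})|\,\|{\mathcal C}\|\,(1+\diam{\mathcal C})^{1/2}\prod_{\Gamma\in{\mathcal C}}\bar w(\Gamma)\;,
\end{equation}
with clusters taken on the whole line, has a bounded sum. Only clusters covering both $i$ and $j$ contribute to $\partial_{z_1}\partial_{z_2}\log\Xi$. By Cauchy's estimate, each contributes at most $r^{-2}|u({\mathcal C})|\prod\bar w$. Their diameter is at least $|i-j|$, which proves Eq.~(\ref{eq:two}).

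To compare $L$ with $\infty$, remove the walls from one block of $\Gamma$ at a time. Each difference contains a factor $1-\chi_k\leq L^{-2}\sup_{t\in\Delta_k}|x(t)|^2$. This is $CL^{-2}$ times a square of the kind produced by a third mark. If block $k$ is a $Q$-block, we bound it by Eq.~(\ref{eq:opnorm}) and lose only a constant. The weights $w_z(\Gamma)$ thus differ by at most $CL^{-2}|\Gamma|\bar w(\Gamma)$. The cluster products differ by at most $CL^{-2}\|{\mathcal C}\|\prod\bar w$, which proves Eq.~(\ref{eq:twoL}).

Finally, take $\cS=\cS_A$ and $L=\infty$. The weight of a polymer that avoids the end blocks does not depend on where the interval ends. Define $\langle F;G\rangle_{\rm st}$ by the absolutely convergent cluster series on the whole line. It differs from the series on a finite interval only through clusters that cover $i$ and $j$ and reach an end block or beyond. These have diameter at least $D_i$. This proves Eq.~(\ref{eq:twoT}) and the existence of the limit.

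\end{document}
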